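\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Analytic discs and the local hull of a generic submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a generic $C^2$ submanifold of $\C^N$ of any codimension, and let
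$K$ be its intersection with a small closed ball. We prove that the polynomial
hull of $K$ is the closure of the union of the analytic discs attached to $K$.
If $S$ is smooth and minimal at every point, the interior of the hull is
exactly the set of centers of the attached discs of defect zero. The closure
cannot be omitted, even for a minimal hypersurface.
\end{abstract}

\section{Introduction}

Let $S$ be a generic submanifold of $\C^N$ of real codimension $m$, and let
$\Delta$ be the unit disc. An analytic disc is a continuous map
$f:\bar\Delta\to\C^N$ which is holomorphic on $\Delta$. It is attached to a
set $E$ if $f(\de\Delta)\subseteq E$. When $E$ is compact, such a disc lies in
the polynomial hull $\widehat E$.

Since the work of Bishop \cite{Bi}, attached discs have been the main tool for
finding points in the hull of $S$; see \cite{HT}, \cite{BER} and \cite{MP}.
Near a minimal point they fill a wedge, by the theorems of Tr\'epreau
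\cite{Tre} and Tumanov \cite{Tu}. Trapani \cite{Tra} approached the hull
through the evaluation map $\mu_0(f)=f(0)$. He computed the image of its
differential, which is all of $\C^N$ precisely when the disc has defect zero;
see also \cite{BRT}. These results bound the hull from below. They do not say
how much of it the discs miss.

In this paper we answer that question locally. Assume that $S$ is of class
$C^2$, and take affine coordinates centered at a point of $S$ in which the
tangent space is $\C^{N-m}\times\R^m$. Let $B$ be any sufficiently small open
ball centered at the origin, and put $K=S\cap\bar B$. Let $\cM$ be the set of
discs attached to $S\cap B$ which are as smooth as $S$ up to an arbitrarily
small loss. We prove in Theorem \ref{hull} that
\[
\widehat K=\overline{\mu_0(\cM)} .
\]
No minimality and no condition on the Levi form is needed. More precisely, the
Jensen measures on $K$ are exactly the weak limits of the boundary measures of
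these discs. The proof also shows that $\widehat K$ depends on $K$ in a
Lipschitz way (Corollary \ref{stable}).

At interior points of $\widehat K$ no approximation is needed. Each of them is
the center of a bounded disc of finite area whose boundary values lie in $K$
almost everywhere (Theorem \ref{interior}). If $S$ is smooth and minimal at
every point, and $\cM_0\subseteq\cM$ is the set of discs of defect zero, then
\[
\operatorname{int}\widehat K=\mu_0(\cM_0),
\]
and this set is dense in $\widehat K$ (Theorem \ref{minimal}). This identifies
the image of the open map studied in \cite{Tra}. We do not know whether the
last displayed equality holds without minimality.

Nothing similar is true for general compact sets. Stolzenberg \cite{St} found
a nontrivial hull which contains no disc. Poletsky \cite{Po} and Bu and
Schachermayer \cite{BS} describe every hull by discs, but only most of the
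boundary of these discs is near the set. Porten \cite{Por} showed that the
whole boundary cannot always be kept near the set, even if the set is
connected. J\"oricke \cite{Jo} describes the envelope of holomorphy of a
domain by discs with boundary in the domain, which is an open condition. Lebl,
Noell and Ravisankar \cite{LNR} study unions of attached discs near CR
singularities, and give sets for which the construction has to be iterated.
The closest exact description of a hull that we know is Shcherbina's theorem
\cite{Sh} on graphs over the boundary of a convex domain in $\C\times\R$,
which is special to $\C^2$.

Our proof starts from a Poletsky disc and alternates two operations. The first
is the classical solution of Bishop's equation by contraction in $L^2$. It
puts the boundary on $S$, but a small part of the disc may be thrown far out
of the ball. The second cuts the disc where it leaves the ball, as one stops a
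martingale. This takes part of the boundary off $S$ again. The main point is
that, because the ball is strictly convex, the new error is at most half the
old one. The area stays bounded during the iteration, and this is just enough
to smooth the limit.

In the last section we consider hypersurfaces, and show that the closure in
the first formula is necessary.

\section{Preliminaries}

Let $\sigma$ be normalized arc length on $\de\Delta$ and $\|\cdot\|$ the norm
of $L^2(\sigma)$. Let $T$ be the Hilbert transform, so that $u+iTu$ extends
holomorphically and $Tu$ has mean zero. We write $P[u]$ for the Poisson
integral of $u$, extended to $\de\Delta$ by $u$ itself. Maps in the Hardy
space $H^2$ are identified with their boundary values. If $\psi:\Delta\to
\Delta$ is holomorphic, $\psi(0)=0$ and $u\in L^2$, then the boundary values
of $P[u]\circ\psi$ are $P[u](\psi(\zeta))$ for almost every $\zeta$, and
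\begin{equation}\label{subord}
\int P[u]\circ\psi\,d\sigma=\int u\,d\sigma,\qquad
\|P[u]\circ\psi\|\le\|u\| .
\end{equation}
This is the subordination principle of Littlewood and Ryff \cite{Ry}.

The \emph{area} of $f=\sum a_j\zeta^j$ is
\begin{equation}\label{area}
\cA(f)=\sum j|a_j|^2=\frac1\pi\int_\Delta|f'|^2
=\iint\frac{|f(\zeta)-f(\eta)|^2}{|\zeta-\eta|^2}\,d\sigma(\zeta)d\sigma(\eta).
\end{equation}
A set of maps with bounded areas and bounded centers is relatively compact in
$H^2$. On such a set, convergence in $L^2$ is equivalent to locally uniform
convergence in $\Delta$.

Let $S$ be generic of class $C^k$, $2\le k\le\infty$. In the coordinates of
the Introduction write $(z,w)\in\C^{N-m}\times\C^m$ and $w=x+iy$. Near the
origin $S$ is a graph $y=h_0(z,x)$, with $h_0(0)=0$ and $Dh_0(0)=0$. Dilate
the ball of radius $\tau$ to the unit ball $B$, and multiply the new graphing
map $\tau^{-1}h_0(\tau\,\cdot)$ by a fixed cutoff function equal to $1$ on the
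ball of radius $2$. The $C^2$ norm of the product tends to $0$ with $\tau$. So
for every sufficiently small $\tau$ we are in the following situation, which
we assume until the end of Section 4:
\begin{equation}\label{normal}
\begin{gathered}
S=\{\rho=0\},\qquad \rho(z,w)=y-h(z,x),\qquad h(0)=0,\\
|Dh|\le\lambda\quad\text{and}\quad|D^2h|\le\lambda\quad\text{everywhere},
\qquad\lambda=1/12 .
\end{gathered}
\end{equation}
In particular $\rho$ is $2$-Lipschitz. Let $B_r$ be the open ball of radius
$r$ about $0$, put $d_r=\dist(\cdot,B_r)$, and let $K=S\cap\bar B$. Along the
curve in $S$ lying over a ray $t\mapsto(tz,tx)$, the norm increases at a rate
which is at least half the speed. Projecting a point $q$ to $S$ in the $y$
direction and following such a curve, we get
\begin{equation}\label{distK}
\dist(q,S\cap B)\le3|\rho(q)|+2d_1(q).
\end{equation}
Hence $K$ is the closure of $S\cap B$.

Fix $\alpha\in(1/2,1)$. For a $C^\alpha$ disc $f$ attached to $S$, let $A$ be
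the $m\times N$ matrix $\de\rho/\de(z,w)$ evaluated along $f$. Thus
$D\rho(f)v=2\Re(Av)$. The \emph{defect} of $f$ is the dimension of the space
of $\gamma\in C^\alpha(\de\Delta,\R^m)$ such that $\gamma^tA$ extends
holomorphically to $\Delta$. It is invariant under the automorphisms of
$\Delta$.

We let $\cM$ be the set of discs attached to $S\cap B$ which are of class
$C^\beta$ for every $\beta<k$, and $\cM_0$ the subset of those of defect zero.
The set $\cM$ contains the constant discs and is invariant under
automorphisms, so $\mu_0(\cM)$ is the union of all its discs.

We use the following three known results.

\begin{theorem}[{\cite[Theorems 4.1, 4.2 and 4.8]{Tra}}]\label{trapani}
Let $f$ be a $C^\alpha$ disc of defect zero attached to $S$.

a) For every $c\in\C^N$ there is a $C^\alpha$ analytic disc $v$ with $v(0)=c$
and $D\rho(f)v=0$ on $\de\Delta$.

b) Near $f$, the $C^\alpha$ discs attached to $S$ form a $C^1$ Banach
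manifold. On it, evaluation at $0$ is a submersion into $\C^N$, and evaluation
at $1$ is a submersion into $S$.

If $S$ is $C^\infty$, the same holds with $C^{1,\alpha}$ in place of
$C^\alpha$.
\end{theorem}

\begin{theorem}[\cite{Tu}; see also \cite{BRT}, \cite{BER}]\label{tumanov}
If $S$ is $C^\infty$ and minimal at $q$, then every neighborhood of $q$
contains a $C^{1,\alpha}$ disc $f$ of defect zero attached to $S$, with
$f(1)=q$.
\end{theorem}

A Jensen measure for a point $p$ is a compactly supported probability measure
$\mu$ such that $u(p)\le\int u\,d\mu$ for every plurisubharmonic $u$. Recall
that $p\in\widehat E$ if and only if $E$ carries such a measure.

\begin{theorem}[\cite{Po}, \cite{BS}]\label{poletsky}
Let $\mu$ be a Jensen measure for $p$, supported in an open ball $\Omega$.
There are maps $g_j$, holomorphic near $\bar\Delta$ and with values in
$\Omega$, such that $g_j(0)=p$ and $(g_j)_*\sigma\to\mu$ weakly.
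\end{theorem}

We need a test for defect zero which survives perturbations that are small
only in $L^2$.

\begin{definition}
Let $J$ be the $N\times m$ matrix such that $Ja=(0,ia)$ for $a\in\R^m$. A
\emph{frame} is a bounded holomorphic map $V:\Delta\to\C^{N\times m}$ with
$V(0)=J$. We let $D\rho(f)$ act on each column of $V$, and we measure $V$ and
$D\rho(f)V$ in the Hilbert--Schmidt norm.
\end{definition}

\begin{lemma}\label{test}
Let $f$ be a $C^\alpha$ disc attached to $S$. If $\|D\rho(f)V\|\le1/2$ for
some frame $V$, then $f$ has defect zero. Conversely, if $f$ has defect zero,
then $D\rho(f)V=0$ for some frame $V$.
\end{lemma}

\begin{proof}
The converse is part a) of Theorem \ref{trapani}. Suppose that $\gamma$ is
real and $\gamma^tA$ extends holomorphically, and let $a=\int\gamma\,d\sigma$.
Since $2\,\de\rho/\de w=-h_x-iI$, the map $\gamma^t-i\gamma^th_x$ extends
holomorphically. Hence $\|\gamma-a\|\le\lambda\|\gamma\|$, and so
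$\|\gamma\|\le\frac{12}{11}|a|$. By the mean value property,
\[
\int\gamma^tD\rho(f)Va\,d\sigma=\Re\big(2(\gamma^tA)(0)Ja\big)=|a|^2 .
\]
The left side is at most $\frac6{11}|a|^2$. Therefore $a=0$ and $\gamma=0$.
\end{proof}

The next lemma adds parameters to Theorem \ref{poletsky}. It is proved by the
usual device of gluing discs with outer functions.

\begin{lemma}\label{family}
Let $E\subset\C^l$ be a compact subset of the ball $\{|q|<R\}$. Let $c$ be a
continuous map from a compact metric space $Q$ to $\widehat E$, and let
$\eps>0$. There is a family of analytic discs $g_a$, $a\in Q$, continuous in
the $C^1$ topology, such that
\[
g_a(0)=c(a),\qquad|g_a|\le4R,\qquad\|\dist(g_a,E)\|\le\eps .
\]
\end{lemma}

\begin{proof}
Choose a partition of unity $\chi_1,\dots,\chi_s$ on $Q$ and points $a_j$ such
that $|c(a)-c(a_j)|\le\eps/4$ on the support of $\chi_j$. Theorem
\ref{poletsky} gives discs $G_j$ with $G_j(0)=c(a_j)$, $|G_j|<R$ and
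$\sum\|\dist(G_j,E)\|^2\le\eps^2/16$.

Put $t_0=0$ and $t_j=\chi_1(a)+\dots+\chi_j(a)$. Let $\theta:\R\to[0,1]$ be
smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For
$\kappa,L>0$ and $0\le t\le1$ define
\[
u_j(e^{2\pi it})=1-\theta\Big(\frac{t-t_{j-1}}\kappa\Big)
\theta\Big(\frac{t_j-t}\kappa\Big),\qquad
\omega_j=\zeta\,e^{-L(u_j+iTu_j)},
\]
\[
g_a=c(a)+\sum_j\big(G_j\circ\omega_j-G_j(0)\big).
\]
This family is continuous in $a$, and $g_a(0)=c(a)$.

At each point of $\de\Delta$, all the $u_j$ except at most one are equal to
$1$. By the Schwarz lemma, the terms with $u_j=1$ contribute at most
$2Rse^{-L}$. We take $L$ so large that this is less than $\min(R,\eps/4)$.
Then $|g_a|\le4R$.

Outside a set of measure $2s\kappa$, one of the $u_j$ vanishes. At such a
point $\chi_j(a)>0$, $|\omega_j|=1$ and $|g_a-G_j\circ\omega_j|\le\eps/2$. By
\eqref{subord}, the integral of $\dist(G_j\circ\omega_j,E)^2$ over
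$\{|\omega_j|=1\}$ is at most $\|\dist(G_j,E)\|^2$. Hence
$\|\dist(g_a,E)\|\le3\eps/4+5R\sqrt{2s\kappa}$, and we take $\kappa$ small.
\end{proof}

\section{The operators}

The first operator attaches a disc to $S$ by changing its $w$ component.

\begin{lemma}\label{bishop}
For $g=(Z,W)\in H^2$ there is a unique $\cB g=(Z,\tilde W)\in H^2$ such that
$\Re\tilde W(0)=\Re W(0)$ and $\rho(\cB g)=0$ almost everywhere on
$\de\Delta$. The operator $\cB$ is continuous on $H^2$ and has the following
properties.

a) $\|\cB g-g\|\le2\|\rho(g)\|$.

b) $\cA(\cB g)\le2\cA(Z)$.

c) If $g'\in H^2$, then $\cB g$ is continuous on $\bar\Delta$ and, with an
absolute constant $C$,
\[
\sup|\cB g-g|^2\le C\,\|\rho(g)\|\,\big(\|\rho(g)\|+\|g'\|\big).
\]

d) If $Z$ is of class $C^s$ on $\bar\Delta$, where $1<s\le k$, then $\cB g$ is
of class $C^\beta$ for every $\beta<s$.
\end{lemma}

\begin{proof}
The conditions mean that $\tilde W=\tilde X+ih(Z,\tilde X)$, where $\tilde X$
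solves Bishop's equation
\[
\tilde X=\Re W(0)-Th(Z,\tilde X).
\]
The right side is a contraction in $L^2$, with constant $\lambda$, and it is
Lipschitz in $g$. This gives existence, uniqueness and continuity.

Write $\tilde W-W=\xi+i\eta$. Since $\xi$ has mean zero, $\|\xi\|\le\|\eta\|$.
Also $|\eta|\le\lambda|\xi|+|\rho(g)|$. Hence
$\|\eta\|\le\|\rho(g)\|/(1-\lambda)$, which gives a).

For real $t$ put $\delta_tF(\zeta)=F(e^{it}\zeta)-F(\zeta)$, and let
$\tilde Y=\Im\tilde W$. Since $\delta_t\tilde W$ vanishes at $0$,
\[
\|\delta_t\tilde X\|^2=\|\delta_t\tilde Y\|^2\le
\lambda^2\big(\|\delta_tZ\|^2+\|\delta_t\tilde X\|^2\big).
\]
Therefore $\|\delta_t\cB g\|^2\le2\|\delta_tZ\|^2$. By the last expression in
\eqref{area}, this proves b). Dividing by $t^2$ we also get
$\|(\cB g)'\|\le\sqrt2\,\|Z'\|$. Now c) follows from a) and the inequality
$\sup|F|^2\le\|F\|^2+4\pi\|F\|\,\|F'\|$.

In d), the map $(\zeta,\tilde W(\zeta))$ is an analytic disc attached to
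\[
\{(\zeta,w):\ |\zeta|=1,\ \Im w=h(Z(\zeta),\Re w)\}.
\]
This is a $C^s$ manifold, and it is totally real because $\lambda<1$. By
Chirka's theorem \cite{Ch}, an analytic disc attached to a totally real $C^s$
manifold, $s>1$, is of class $C^\beta$ for every $\beta<s$.
\end{proof}

Fix $0<r\le1$ and write $d=d_r$. The next lemma is the place where the
strict convexity of the ball enters. It says that a disc whose boundary is
almost inside $B_r$ is almost constant, in the sense of harmonic measure, as
seen from a point where it meets the sphere.

\begin{lemma}\label{convex}
Let $f\in H^2$, let $\zeta\in\Delta$ satisfy $|f(\zeta)|=r$, and put
$\delta=P[d(f)](\zeta)$. Then
\[
P\big[\,|f-f(\zeta)|\,\big](\zeta)\le\sqrt{2\delta}+\delta .
\]
Moreover, let $\phi:\C^N\to\R^l$ be a $C^2$ map such that $|D^2\phi|\le L$ and
$|D\phi(q)-D\phi(q')|\le2L$ for all $q,q'$. Then
\[
\big|\phi(f(\zeta))-P[\phi(f)](\zeta)\big|\le3L\delta .
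\]
In particular this holds for $\phi=\rho$, with $L=\lambda$.
\end{lemma}

\begin{proof}
Put $u=f(\zeta)$, and let $\pi(q)$ be the point of $\bar B_r$ nearest to $q$.
With the real scalar product,
\[
\tfrac12|\pi(q)-u|^2\le r^2-\langle u,\pi(q)\rangle
\le r^2-\langle u,q\rangle+d(q).
\]
The harmonic function $r^2-\langle u,f\rangle$ vanishes at $\zeta$. Hence
\[
P\big[\,|\pi(f)-u|^2\big](\zeta)\le2\delta ,
\]
and the first inequality follows.

Let $\Phi(q)=\phi(q)-\phi(u)-D\phi(u)(q-u)$. This map is $2L$-Lipschitz, so
\[
|\Phi(q)|\le\tfrac L2|\pi(q)-u|^2+2L\,d(q).
\]
Since $P[\Phi(f)](\zeta)=P[\phi(f)](\zeta)-\phi(u)$, the second inequality
follows too.
\end{proof}

We now define the second operator. Let $f$ have finite area and $|f(0)|<r$.
Let $\Omega_f$ be the component of $\{\zeta\in\Delta:|f(\zeta)|<r\}$ which
contains $0$. It is simply connected, by the maximum principle. Let
$\psi_f:\Delta\to\Omega_f$ be the conformal map with $\psi_f(0)=0$ and
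$\psi_f'(0)>0$, and put
\[
\cC f=f\circ\psi_f .
\]
Then $|\cC f|<r$ on $\Delta$ and $\cC f(0)=f(0)$. Since $\psi_f$ is injective,
$\cC$ does not increase the area of any component of $f$.

\begin{lemma}\label{cut}
Put $e=\|d(f)\|$.

a) If $\rho(f)=0$ almost everywhere, then $\|\rho(\cC f)\|\le3\lambda e$.

b) For $\phi$ as in Lemma \ref{convex},
$\big|\int\phi(\cC f)\,d\sigma-\int\phi(f)\,d\sigma\big|\le3Le$.

c) If $V$ is a frame bounded by $R$, then so is $V\circ\psi_f$, and
\[
\|D\rho(\cC f)(V\circ\psi_f)\|\le\|D\rho(f)V\|+\lambda R(\sqrt{2e}+e).
\]

d) On every set of maps with bounded areas and with $|f(0)|<r$, the operator
$\cC$ is continuous in $L^2$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_f$. For almost every $\zeta\in\de\Delta$, either
$|\psi(\zeta)|=1$, or $\psi(\zeta)\in\Delta$ and $|f(\psi(\zeta))|=r$. We claim
that almost everywhere
\[
\big|\phi(\cC f)-P[\phi(f)]\circ\psi\big|\le3L\,P[d(f)]\circ\psi .
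\]
In the first case the left side is zero, and in the second case this is Lemma
\ref{convex}. Together with \eqref{subord}, the claim gives a) and b).

If $\eta\in\Delta$ and $|f(\eta)|=r$, we write $V(\eta)=P[V](\eta)$ and obtain
\[
|D\rho(f(\eta))V(\eta)|\le P\big[\,|D\rho(f)V|\,\big](\eta)
+\lambda R\,P\big[\,|f-f(\eta)|\,\big](\eta).
\]
By Lemma \ref{convex}, the function $|D\rho(\cC f)(V\circ\psi)|$ is therefore
bounded almost everywhere on $\de\Delta$ by
\[
\Big(P\big[\,|D\rho(f)V|\,\big]
+\lambda R\big(\sqrt{2P[d(f)]}+P[d(f)]\big)\Big)\circ\psi .
\]
This bound is trivial where $|\psi|=1$. Now c) follows from \eqref{subord}.

To prove d), let $f_j\to f$. Every compact subset of $\Omega_f$ lies in
$\Omega_{f_j}$ for large $j$. If $\eta\in\Delta\cap\de\Omega_f$, then
$|f(\eta)|=r$ and $f$ is not constant. By the maximum principle there are
points arbitrarily near $\eta$ where $|f|>r$, and each of them lies outside
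$\Omega_{f_j}$ for large $j$. So $\Omega_{f_j}\to\Omega_f$ in the sense of
kernel convergence. By Carath\'eodory's theorem \cite[Theorem 1.8]{Pom},
$\psi_{f_j}\to\psi_f$ locally uniformly. Hence $\cC f_j\to\cC f$ locally
uniformly, and also in $L^2$ since the areas are bounded.
\end{proof}

Alternating the two operators gives the main estimate.

\begin{proposition}\label{iterate}
Let $g$ have finite area, put $\eps=\|\rho(g)\|+\|d(g)\|$, and assume that
$|g(0)|+4\eps<r$. Then the maps
\[
f_0=\cB g,\qquad f_{j+1}=\cB\,\cC f_j
\]
are defined for all $j$. They have the following properties, where $C$ is an
absolute constant.

a) $\rho(f_j)=0$ almost everywhere, $\|d(f_j)\|\le2^{1-j}\eps$, and
$\cA(f_j)\le2\cA(g)$.

b) $f_j(0)=g(0)+Jb_j$, with $b_j\in\R^m$ and $|b_j|\le4\eps$.

c) If $|D\phi|\le L$ and $|D^2\phi|\le L$, then
$\big|\int\phi(f_j)\,d\sigma-\int\phi(g)\,d\sigma\big|\le CL\eps$.

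d) If $V$ is a frame bounded by $R$, there are frames $V_j$ bounded by $R$
such that $\|D\rho(f_j)V_j\|\le\|D\rho(g)V\|+CR\sqrt\eps$.
\end{proposition}

\begin{proof}
Put $e_j=\|d(f_j)\|$. By Lemma \ref{bishop} we have $\|f_0-g\|\le2\eps$ and
$e_0\le2\eps$. Suppose that $f_j$ is defined and $|f_j(0)|<r$. Parts a) of
Lemmas \ref{bishop} and \ref{cut} give
\begin{equation}\label{step}
\|f_{j+1}-\cC f_j\|\le6\lambda e_j=e_j/2 .
\end{equation}
Since $d(\cC f_j)=0$, it follows that $e_{j+1}\le e_j/2$.

The operator $\cC$ fixes the center, and $\cB$ changes only its $y$ component.
By \eqref{step} the total displacement of the center is at most
$2\eps+\sum e_j/2\le4\eps$. So $|f_{j+1}(0)|<r$, the induction continues, and
b) holds.

The $z$ component is unchanged by $\cB$, and its area is not increased by
$\cC$. Hence part b) of Lemma \ref{bishop} bounds the area of every $f_j$ by
$2\cA(g)$. This completes a).

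For c) and d), observe that replacing a map $F$ by $\cB F$ changes
$\int\phi(F)\,d\sigma$ by at most $L\|\cB F-F\|$. It changes $\|D\rho(F)V\|$
by at most $\lambda R\|\cB F-F\|$. The effect of $\cC$ is bounded in parts b)
and c) of Lemma \ref{cut}. We take $V_0=V$ and $V_{j+1}=V_j\circ\psi_{f_j}$,
and sum the resulting geometric series.
\end{proof}

By a \emph{generalized disc} attached to a compact set $E$ we mean a map of
finite area whose boundary values lie in $E$ almost everywhere. Such a map is
bounded and takes its values in $\widehat E$. By part a) of Proposition
\ref{iterate}, a subsequence of the $f_j$ converges in $L^2$ to a generalized
disc attached to $S\cap\bar B_r$. We now show that generalized discs can be
smoothed without leaving $B$.

\begin{proposition}\label{smooth}
Let $f$ be a generalized disc attached to $S\cap\bar B_r$, where $r<1$. For
$0<t<1$ put $f^t(\zeta)=f(t\zeta)$.

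a) As $t\to1$ we have $\sup|\cB f^t-f^t|\to0$. In particular
$\cB f^t\in\cM$ for $t$ near $1$, and $\cB f^t\to f$ in $L^2$.

b) If $\|D\rho(f)V\|\le1/8$ for some frame $V$, then $f(0)\in\mu_0(\cM_0)$.
\end{proposition}

\begin{proof}
Put $s=1-t$ and $f=\sum a_j\zeta^j$. Then
\[
\frac{\|f^t-f\|^2}{s}=\sum_{j\ge1}j|a_j|^2\,\frac{(1-t^j)^2}{js},\qquad
s\,\|(f^t)'\|^2=\sum_{j\ge1}j|a_j|^2\,js\,t^{2j}.
\]
In both sums the factor multiplying $j|a_j|^2$ is at most $1$, and it tends to
$0$ for each fixed $j$. Since $f$ has finite area,
\begin{equation}\label{littleo}
\|\rho(f^t)\|\le2\|f^t-f\|=o(s^{1/2}),\qquad\|(f^t)'\|=o(s^{-1/2}).
\end{equation}
Now a) follows from parts c) and d) of Lemma \ref{bishop}.

To prove b), let $|V|\le R$ and $V^t(\zeta)=V(t\zeta)$. By bounded
convergence, $\|D\rho(f^t)V^t\|\le1/6$ for $t$ near $1$. Put
$\delta=12(\|f^t-f\|+s)$, so that $\delta=o(s^{1/2})$. Consider
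\[
g_a=f^t+V^ta,\qquad a\in\R^m,\quad|a|\le\delta .
\]
For $t$ near $1$, Taylor's formula gives
\[
\|\rho(g_a)\|\le\delta/6+\delta/6+\lambda R^2\delta^2\le\delta/2 .
\]
Hence $\cB g_a(0)=f(0)+J(a+b(a))$, where $b$ is continuous and
$|b(a)|\le\delta$. By Brouwer's theorem there is an $a$ with $a=-b(a)$. The
corresponding disc $F=\cB g_a$ has center $f(0)$.

By Cauchy's estimate and \eqref{littleo},
$\|g_a'\|\le\|(f^t)'\|+\delta R/s=o(s^{-1/2})$. So Lemma \ref{bishop} shows
that $\sup|F-f^t|\to0$, and that $F\in\cM$ for $t$ near $1$. Then also
$\|D\rho(F)V^t\|\le1/2$ for $t$ near $1$, and $F$ has defect zero by Lemma
\ref{test}.
\end{proof}

\section{The image of the evaluation map}

\begin{theorem}\label{hull}
Let $S$ be of class $C^2$ and as in \eqref{normal}. Then:

a) $\widehat K=\overline{\mu_0(\cM)}$.

b) The Jensen measures carried by $K$ are exactly the weak limits of the
measures $f_*\sigma$ with $f\in\cM$.
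\end{theorem}

\begin{proof}
Clearly $\overline{\mu_0(\cM)}\subseteq\widehat K$, and a weak limit of
measures $f_*\sigma$ is a Jensen measure on $K$. Conversely, let $\mu$ be a
Jensen measure for $p$ carried by $K$. Its barycenter is $p$. It is enough to
find $F_j\in\cM$ with $(F_j)_*\sigma\to\mu$, for then $F_j(0)\to p$.

If $|p|=1$, then $\int|q-p|^2d\mu(q)=\int|q|^2d\mu(q)-1\le0$. So $\mu$ is the
point mass at $p$, and $p\in K$. By \eqref{distK} we can use constant discs.

Let $|p|<1$, and take the discs $g_j$ of Theorem \ref{poletsky}. They are
uniformly bounded, so $\|\dist(g_j,K)\|\to0$. Choose $r_j<1$ tending to $1$.
Then
\[
\eps_j=\|\rho(g_j)\|+\|d_{r_j}(g_j)\|\to0,
\]
and Proposition \ref{iterate} applies to $g_j$, with $r=r_j$, for large $j$.
Let $G_j$ be a generalized disc obtained as a limit of the iteration. By
Proposition \ref{smooth} there is $F_j\in\cM$ with $\|F_j-G_j\|\le1/j$. For
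every smooth $\phi$ with compact support, part c) of Proposition
\ref{iterate} gives
\[
\int\phi(F_j)\,d\sigma-\int\phi(g_j)\,d\sigma=O(\eps_j+1/j).
\]
Hence $(F_j)_*\sigma\to\mu$.
\end{proof}

In general the hull is only an upper semicontinuous function of the compact
set. Here much more is true.

\begin{corollary}\label{stable}
There is an absolute constant $C$ such that, if a compact set $E$ lies within
distance $\eps$ of $K$, then $\widehat E$ lies within distance $C\eps$ of
$\widehat K$. In particular, on the family of all sets $K$ arising from
\eqref{normal}, the map $K\mapsto\widehat K$ is Lipschitz for the Hausdorff
distance.
\end{corollary}

\begin{proof}
Let $\eps>0$ and $p\in\widehat E$. Theorem \ref{poletsky} gives a disc $g$
with $g(0)=p$ and $\|\dist(g,K)\|\le2\eps$. Thus
$\|\rho(g)\|+\|d_1(g)\|\le6\eps$. If $|p|+24\eps<1$, Proposition
\ref{iterate} with $r=1$ gives a generalized disc attached to $K$ whose center
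is within $24\eps$ of $p$.

Otherwise $p$ is within $24\eps$ of a point $u$ of the unit sphere. Lemma
\ref{convex}, applied to $g+u-p$ at $\zeta=0$, gives $|\rho(u)|\le C\eps$. We
conclude by \eqref{distK}.
\end{proof}

\begin{remark}
Part a) of Theorem \ref{hull} extends to $C^2$ CR submanifolds which are not
generic. Such a manifold is locally the graph of a CR map $G$ over a generic
manifold $S$. If the ball is small, $G$ is a uniform limit on $K$ of
polynomial maps, by the theorem of Baouendi and Treves \cite{BT}. These maps
converge uniformly on $\widehat K$ to a map $\widehat G$, and the hull of the
graph of $G|_K$ is the graph of $\widehat G$. So this hull is the closure of
the union of the attached discs $(f,\widehat G\circ f)$, $f\in\cM$.
\end{remark}

We turn to the interior of $\widehat K$. The following lemma will give us
Poletsky discs which come with a frame. Its proof uses the classical argument
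for separately analytic functions. For $R\ge1$ put
\[
E_R=\{(q,V)\in K\times\C^{N\times m}:\ |V|\le R,\ |D\rho(q)V|\le1/16\}.
\]

\begin{lemma}\label{cross}
Let $O$ be a component of $\operatorname{int}\widehat K$ which meets
$\mu_0(\cM_0)$. For every compact $Q\subset O$ there is an $R$ such that
$Q\times\{J\}\subseteq\widehat{E_R}$.
\end{lemma}

\begin{proof}
Since $E_R$ contains $K\times\{|V|\le1/32\}$, we have
\begin{equation}\label{thin}
O\times\{|V|\le1/32\}\subseteq\widehat{E_R}.
\end{equation}

Let $E$ be the set of $(q,V)\in E_1$ with $D\rho(q)V=0$. Take $f\in\cM_0$ with
$f(0)\in O$. By Lemma \ref{test}, all $C^\alpha$ discs attached to $S$ and
close to $f$ have defect zero. They are attached to $K$, and by Theorem
\ref{trapani} their centers cover a nonempty open subset of $O$. Let $p$ be
one of these centers. Applying part a) of Theorem \ref{trapani} to a real
basis of $\C^N$, we see that $\{p\}\times\{|V|\le1/l\}\subseteq\widehat E$ for
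some integer $l$. For fixed $l$ this is a closed condition on $p$. By Baire's
theorem, one value of $l$ works for all $p$ in an open ball $U\subset O$.
Multiplication of $V$ by $R$ maps $E$ into $E_R$, so for every $R\ge1$
\begin{equation}\label{thick}
U\times\{|V|\le R/l\}\subseteq\widehat{E_R}.
\end{equation}

By the two constants theorem there is $\theta\in(0,1)$ such that
\[
\sup_Q|u|\le\big(\sup_O|u|\big)^{1-\theta}\big(\sup_U|u|\big)^\theta
\]
for every bounded holomorphic function $u$ on $O$. Let $\Pi$ be a polynomial
with $|\Pi|\le1$ on $E_R$, and write $\Pi(p,\tau J)=\sum c_j(p)\tau^j$. By
\eqref{thin}, \eqref{thick} and Cauchy's estimates,
\[
|c_j|\le(32\sqrt m)^j\ \text{ on }O,\qquad
|c_j|\le(l\sqrt m/R)^j\ \text{ on }U .
\]
So for a large $R$, independent of $\Pi$, we have $|c_j|\le2^{-j}$ on $Q$.
Hence $|\Pi|\le2$ on $Q\times\{J\}$. Applying this to the powers of $\Pi$, we
get $|\Pi|\le1$ there.
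\end{proof}

\begin{theorem}\label{interior}
Let $S$ be of class $C^2$ and as in \eqref{normal}, and let $O$ be a component
of $\operatorname{int}\widehat K$.

a) Every point of $O$ is the center of a generalized disc attached to $K$.

b) If $O$ meets $\mu_0(\cM_0)$, then $O\subseteq\mu_0(\cM_0)$.
\end{theorem}

\begin{proof}
a) Fix $p\in O$, and take $\delta>0$ such that
\[
Q=\{p+Ja:\ a\in\R^m,\ |a|\le\delta\}\subset O .
\]
Note that $O\subseteq B$. Let $\eps>0$ and $r=1-\eps$. Lemma \ref{family}
gives a continuous family of discs $g_a$ with $g_a(0)=p+Ja$ and
$\|\dist(g_a,K)\|\le\eps$. Then $\|\rho(g_a)\|+\|d_r(g_a)\|\le4\eps$. We take
$\eps$ so small that $16\eps\le\delta$ and $|q|+16\eps<r$ on $Q$.

Proposition \ref{iterate} now applies to every $g_a$. It gives maps $f_{j,a}$
of uniformly bounded area, with
\[
f_{j,a}(0)=p+J(a+b_j(a)),\qquad|b_j(a)|\le\delta .
\]
Each $b_j$ is continuous, by Lemma \ref{bishop} and part d) of Lemma
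\ref{cut}. By Brouwer's theorem there is $a_j$ with $a_j=-b_j(a_j)$. The maps
$F_j=f_{j,a_j}$ all have center $p$, and $\|d_r(F_j)\|\to0$. A subsequence
converges in $L^2$ to a generalized disc $f$ attached to $S\cap\bar B_r$, with
$f(0)=p$.

b) Choose $R$ for $Q$ as in Lemma \ref{cross}. This time we apply Lemma
\ref{family} to the set $E_R$ and the map $a\mapsto(p+Ja,J)$. We obtain discs
$g_a$ as before, together with frames $V_a$ such that
\[
|V_a|\le R'=4(R+2),\qquad\|D\rho(g_a)V_a\|\le1/16+(\lambda R+2)\eps .
\]
The bound $R'$ does not depend on $\eps$. So, if $\eps$ is small, part d) of
Proposition \ref{iterate} gives frames $V_j$ with $|V_j|\le R'$ and
$\|D\rho(F_j)V_j\|\le1/8$.

Pass to a subsequence along which $F_j\to f$ in $L^2$ and the $V_j$ converge
weakly to a frame $V$. The $V_j$ are uniformly bounded and
$D\rho(F_j)\to D\rho(f)$ in $L^2$. Hence $D\rho(F_j)V_j\to D\rho(f)V$ weakly,
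and $\|D\rho(f)V\|\le1/8$. By part b) of Proposition \ref{smooth},
$p\in\mu_0(\cM_0)$.
\end{proof}

It remains to find one disc of defect zero in each component. We do this by
joining two discs at a boundary point.

\begin{lemma}\label{join}
Let $f\in\cM$, and let $g$ be a $C^{1,\alpha}$ disc of defect zero attached to
$S\cap B$, with $g(-1)=f(1)$. Then $f(0)\in\overline{\mu_0(\cM_0)}$.
\end{lemma}

\begin{proof}
Put $q=f(1)$. For $1/2<t<1$ let
\[
\varphi_t(\zeta)=\frac{\zeta-t}{1-t\zeta},\qquad
G_t=f+g\circ\varphi_t-q .
\]
On $\de\Delta$ we have $|1+\varphi_t|\le2(1-t)/|1-t\zeta|$ and
$|1-\zeta|\le2|1-t\zeta|$. Since $f$ and $g$ are Lipschitz, it follows that
\begin{equation}\label{product}
|f-q|\,|g\circ\varphi_t-q|=O(1-t)
\end{equation}
uniformly on $\de\Delta$. Now
\[
|\rho(q+u+v)-\rho(q+u)-\rho(q+v)+\rho(q)|\le\lambda|u||v| ,
\]
so $\rho(G_t)=O(1-t)$ on $\de\Delta$. Moreover
$\|\varphi_t'\|^2=(1+t^2)/(1-t^2)$, so $\|G_t'\|=O((1-t)^{-1/2})$. By Lemma
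\ref{bishop}, the disc $F_t=\cB G_t$ is of class $C^1$, and
$\sup|F_t-G_t|\to0$ as $t\to1$.

By \eqref{product}, $G_t(\de\Delta)$ lies within $O(\sqrt{1-t})$ of
$f(\de\Delta)\cup g(\de\Delta)$. Hence $F_t$ is attached to $S\cap B$ for $t$
near $1$. Also $F_t(0)\to f(0)$.

For $\zeta\ne-1$ we have $\varphi_t^{-1}(\zeta)\to1$. Therefore
$F_t\circ\varphi_t^{-1}\to g$ in $L^2$. By Lemma \ref{test}, used with a frame
$V$ such that $D\rho(g)V=0$, the disc $F_t\circ\varphi_t^{-1}$ has defect zero
for $t$ near $1$. Then so has $F_t$. Lemma \ref{test} and part b) of
Proposition \ref{smooth} now give $F_t(0)\in\mu_0(\cM_0)$.
\end{proof}

\begin{theorem}\label{minimal}
Let $S$ be of class $C^\infty$, as in \eqref{normal}, and minimal at every
point of $S\cap B$. Then
\[
\operatorname{int}\widehat K=\mu_0(\cM_0),\qquad
\widehat K=\overline{\mu_0(\cM_0)} .
\]
\end{theorem}

\begin{proof}
By Theorem \ref{trapani}, $\mu_0(\cM_0)\subseteq\operatorname{int}\widehat K$.
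By Theorem \ref{tumanov}, after a rotation, Lemma \ref{join} applies to every
$f\in\cM$. So Theorem \ref{hull} shows that $\mu_0(\cM_0)$ is dense in
$\widehat K$. In particular it meets every component of
$\operatorname{int}\widehat K$, and we conclude by Theorem \ref{interior}.
\end{proof}

\begin{remark}
The hypothesis holds for all small balls around a point of finite type.
Suppose instead that $S$ is smooth and is known to be minimal only at $0$. By
Theorems \ref{tumanov} and \ref{trapani} and Lemma \ref{test}, there is $r>0$
such that every point of $S\cap B_r$ lies on the boundary of a $C^{1,\alpha}$
disc of defect zero attached to $S\cap B$. Let $H$ be the hull of
$S\cap\bar B_r$. Theorem \ref{hull} for the ball $B_r$ and Lemma \ref{join}
give $H\subseteq\overline{\mu_0(\cM_0)}$. Theorem \ref{interior} then gives
$\operatorname{int}H\subseteq\mu_0(\cM_0)$.
\end{remark}

\section{The case $m=1$ (necessity of the closure)}

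Theorem \ref{minimal} says nothing about discs through the boundary points of
$\widehat K$, and in general there are none. We use Stolzenberg's set
\cite{St}: a compact $Y_0\subset\C^2$ such that $\widehat{Y_0}\ne Y_0$ and
$\widehat{Y_0}$ contains no nonconstant holomorphic disc. The idea of placing
such a hull in a hypersurface goes back to Catlin; see \cite[Remark 4.5]{NRS}.

\begin{proposition}
There is a $C^\infty$ hypersurface $S\subset\C^3$, tangent to $\{\Im w=0\}$ at
the origin and minimal at every point, with the following property. For every
$r>0$, the hull of $K=S\cap\bar B_r$ contains a point outside $S$ which lies
on no nonconstant holomorphic disc contained in $\widehat K$.
\end{proposition}

\begin{proof}
For $j\ge1$ let $D_j=\{|z_1-4^{-j}|\le4^{-j-1}\}$. Let $Y_j$ be a copy of
$Y_0$, dilated and translated so as to lie in $D_j\times\{|z_2|\le4^{-j}\}$.
Put $Y=\{0\}\cup\bigcup_{j\ge1}Y_j$.

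The set $\Lambda=\{0\}\cup\bigcup D_j$ is compact with connected complement,
so $\widehat Y$ projects into $\Lambda$. By Runge's theorem the characteristic
function of $D_j$ is a uniform limit of polynomials on $\Lambda$. Hence the
part of $\widehat Y$ over $D_j$ is $\widehat{Y_j}$. It follows that a
holomorphic disc in $\widehat Y$ which meets $\widehat{Y_j}$ lies in
$\widehat{Y_j}$, and so is constant.

Let $b_0\ge0$ be a smooth function on $\C^2$ with zero set $Y$, and put
$b=e^{t|z|^2}b_0$. At a point $z\notin Y$, the Laplacian of $b$ is
$e^{t|z|^2}$ times a quadratic polynomial in $t$ with leading coefficient
$4|z|^2b_0(z)\ne0$. Since $Y$ is nowhere dense, we can choose $t$ so that this
Laplacian is nonzero on a countable dense set. Then $b$ is not pluriharmonic
on any open set. So
\[
S=\{(z,w)\in\C^2\times\C:\ \Im w=b(z)\}
\]
contains no germ of complex hypersurface, that is, it is minimal at every
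point.

Given $r$, take $j$ so large that $Y_j\times\{0\}\subseteq K$, and choose
$a\in\widehat{Y_j}\setminus Y_j$. Then $(a,0)\in\widehat K\setminus S$. Let
$(Z,W)$ be a holomorphic disc in $\widehat K$ through $(a,0)$. Since
$\Im w\ge0$ on $\widehat K$, the minimum principle gives $W=0$.

A Jensen measure on $K$ for a point $(z,0)$ gives $\Im w$ mean value zero. So
it is carried by $K\cap\{\Im w=0\}\subseteq Y\times\R$, and therefore
$z\in\widehat Y$. Thus $Z$ is a disc in $\widehat Y$ through $a$, and it is
constant.
\end{proof}

\end{document}
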